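# Fixed-support Wasserstein barycenters in Õ(mn² + mn/ε) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that computes an ε-approximate barycenter of m histograms of size n, together with transport plans, in Õ(mn² + mn/ε) operations when the costs lie in [0,1]. Kroshnin et al. proved the bounds Õ(mn²/ε²) and Õ(mn^{2.5}/ε), which Dvinskikh and Tiapkin improved to Õ(mn²/ε). We gain a further factor min{n, 1/ε}. The running time is nearly linear in the input size for every ε ≥ 1/n, and we prove matching lower bounds in that range.

## 1. Problem and results

Let $\Delta_n$ be the probability simplex, $n\ge2$. The input consists of $p_1,\dots,p_m\in\Delta_n$, weights $w\in\Delta_m$, and cost matrices $C_1,\dots,C_m\in\mathbb R_+^{n\times n}$. Let $\Pi(p,q)$ be the set of nonnegative matrices with row sums $p$ and column sums $q$. Put

$$W_l(q)=\min_{\pi\in\Pi(p_l,q)}\langle C_l,\pi\rangle,\qquad f(q)=\sum_l w_lW_l(q),\qquad f^*=\min_{q\in\Delta_n}f(q).$$

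An *ε-barycenter* is a $q\in\Delta_n$ with $f(q)\le f^*+\varepsilon$.

As in earlier work, we count operations on real numbers, including exp, log and rounding. The notation $\tilde O$ hides factors polylogarithmic in $m$, $n$ and the inverse relative accuracy. "With high probability" (w.h.p.) means that the failure probability is at most any prescribed inverse polynomial in the size of the instance.

### Previous bounds

For costs in $[0,1]$, the bounds are as follows.

| Method | Operations |
|---|---|
| Iterative Bregman projections, Kroshnin et al. [1] | $\tilde O(mn^2/\varepsilon^2)$ |
| Accelerated methods, [1] and Guminov et al. [2] | $\tilde O(mn^{5/2}/\varepsilon)$ |
| FastIBP, Lin et al. [3] | $\tilde O(mn^{7/3}/\varepsilon^{4/3})$ |
| Area convexity, Dvinskikh and Tiapkin [4] | $\tilde O(mn^2/\varepsilon)$ |
| **This paper** | $\tilde O(mn^2+mn/\varepsilon)$ |

To my knowledge, [4] is the best previous bound of this kind; see also the recent comparison in [5]. Two other approaches are relevant.

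- A single transport problem can be solved in $\tilde O(n^2)$ time by network flow methods [9]. For $m,n\ge3$, however, the barycenter linear program is not a minimum-cost flow problem [3]. High-accuracy methods win when ε is small enough, but I know of none that runs in nearly linear time. For example, a cutting-plane method in $q$ with a fast transport oracle costs $\tilde O(mn^3)$. Our bound is smaller whenever $\varepsilon\gg n^{-2}$.
- If only $q$ is wanted and $m$ is large, one can sample the measures. Stochastic mirror descent (see [18]) with a fast transport oracle costs $\tilde O(n^2/\varepsilon^2)$.

### New results

**Theorem 1.** Let $\bar c=\sum_lw_l\|C_l\|_\infty$, where $\|\cdot\|_\infty$ is the largest entry, and let $0<\varepsilon\le\bar c$. There is a randomized algorithm that uses

$$\tilde O\!\left(mn^2+\frac{mn\,\bar c}{\varepsilon}\right)$$

operations and w.h.p. returns $q\in\Delta_n$ and plans $\pi_l\in\Pi(p_l,q)$ with $\sum_lw_l\langle C_l,\pi_l\rangle\le f^*+\varepsilon$. In particular, $q$ is an ε-barycenter.

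**Theorem 2.** Let $n\ge100$ and $0<\varepsilon\le1/20$. Suppose a randomized algorithm reads at most $Q$ cost entries and succeeds with probability at least $2/3$ on every instance with costs in $\{0,1\}$.

- (a) If it returns an ε-barycenter, then $Q=\Omega(n^2\min\{m,\varepsilon^{-2}\})$.
- (b) If it also returns plans as in Theorem 1, then $Q=\Omega(mn^2)$.

**Corollary 3.** For costs in $[0,1]$ and $1/n\le\varepsilon\le1/20$, the randomized complexity of finding an ε-barycenter with plans is $\tilde\Theta(mn^2)$. Without plans it is $\tilde\Theta(n^2\min\{m,\varepsilon^{-2}\})$, apart from $O(m)$ operations to preprocess $w$.

The earlier algorithms in the table are deterministic. Ours is randomized and has large logarithmic factors, so the improvement is asymptotic. The lower bounds use different cost matrices for different $l$.

### Idea of the proof

We keep $\tilde O(1/\varepsilon)$ rounds, but avoid reading the cost matrices in most of them. The $n^2$ dual constraints of each transport problem are replaced by a penalty, which is a linear function plus a total-variation seminorm on a tree with $\tilde O(n)$ nodes. A proximal step for this penalty takes $\tilde O(n)$ operations.

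The penalty is built from $n^2$ edge weights, which are updated lazily. Its total-variation term charges an iterate for the updates that it causes. As a result, one inequality, (14) below, bounds both the optimization error and the total update work.

Several ingredients come from earlier work. The outer method uses the metric of Sherman's area-convex regularizer [6], brought to transport in [7, 4], together with optimistic exponential weights [8]. Evaluating weights at a running average resembles anytime online-to-batch conversion [19]. Detecting slack changes with expanders comes from [9]. Dual potentials with cut-based steps and lazy weights appear in the single-commodity flow algorithms [10, 11].

## 2. Preliminaries

### Cited tools

An unweighted graph $H$ without isolated vertices is a *κ-expander* if every vertex set $X$ with at most half the total volume has at least $\kappa\operatorname{vol}(X)$ outgoing edges. Here volume is the sum of degrees in $H$.

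**Fact A (dynamic expander decomposition; [12, Theorem 4.3 and its construction], based on [13]).** Consider an initially empty graph on $\nu$ vertices that undergoes polynomially many adaptively chosen edge insertions and deletions. W.h.p. one can explicitly maintain a partition of its edges into κ-expanders, called *pieces*, with $\kappa=1/\operatorname{polylog}\nu$ and amortized update time $\operatorname{polylog}\nu$. Each vertex lies in $O(\log\nu)$ pieces. Every entry of an edge into a piece, and every exit, is reported within this time.

**Fact B (tree cut sparsifiers; [14, 15], see also [16]).** Let $G$ be a connected undirected graph on $\nu$ vertices with polynomially bounded integer capacities. In $\tilde O(|E(G)|)$ time one can compute a rooted capacitated tree $\mathcal T$ of polylogarithmic height with leaf set $V(G)$ such that, w.h.p.,

$$\operatorname{cut}_G(X)\le\operatorname{mincut}_{\mathcal T}(X,V(G)\setminus X)\le\alpha_0\operatorname{cut}_G(X)\quad\text{for all }X\subseteq V(G).$$

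Here $\alpha_0=\operatorname{polylog}\nu$.

**Fact C (optimal transport; [9]).** Given $p,q\in\Delta_n$ and $C\in[0,1]^{n\times n}$, a plan in $\Pi(p,q)$ with cost within ε of optimal can be found w.h.p. in $n^2\operatorname{polylog}(n/\varepsilon)$ time.

Fact C is used only to produce the plans once $q$ is known.

### Normalization

We may assume that $w_l=1/m$, that $C_l\in[0,1]^{n\times n}$, and that $\varepsilon\le 1$. To see this, put $k_l=\lceil mw_l\|C_l\|_\infty/\bar c\rceil$ and $m'=\sum_lk_l\in[m,2m]$. Replace measure $l$ by $k_l$ copies, each with cost matrix $mw_lC_l/(\bar ck_l)$, discarding it if $k_l=0$. The new costs lie in $[0,1]$, and the new uniformly weighted objective is $mf/(m'\bar c)$. It suffices to minimize this to accuracy $\varepsilon/(2\bar c)$.

We call each index $l$ a *block* and write $\operatorname{avg}_l=\frac1m\sum_l$.

### Duality

View block $l$ as a complete bipartite graph on a set $V_l$ of $2n$ vertices, with $N=n^2$ edges $e=(i,j)$. For $z=(u,v)\in\mathbb R^{V_l}$ define

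$$(Dz)_{ij}=v_j-u_i,\qquad s_l(z)=C_l-Dz,\qquad Z=[0,1]^{2n}.$$

For $z\in Z$, the entries of the slack $s_l(z)$ lie in $[-1,2]$. We have

$$W_l(q)=\max\{\langle q,v\rangle-\langle p_l,u\rangle:\ z\in Z,\ s_l(z)\ge0\}.\tag{1}$$

Without the restriction $z\in Z$, this is linear programming duality. To obtain an optimizer in $Z$, start with any optimizer and replace $v_j$ by $\min_i(C_{l,ij}+u_i)$. Then $\max v-\min v\le1$. Next replace $u_i$ by $\max_j(v_j-C_{l,ij})$, and shift both vectors so that $\max v=1$.

### Very small ε

By (1), $W_l$ is 1-Lipschitz in $p_l$ for the $\ell_1$ norm. It is also 1-Lipschitz in $C_l$ for the maximum norm. We can therefore round the data to $O(\log(n/\varepsilon))$ bits and solve the resulting linear program exactly in $\tilde O((mn)^{a})$ operations, for an absolute constant $a$. This meets the claimed bound if $1/\varepsilon\ge(mn)^a$.

From now on we assume that $1/\varepsilon$ and the number of rounds $T$ are polynomially bounded in $mn$.

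## 3. An outer method for arbitrary valid penalties

Call a convex function $F:\mathbb R^{2n}\to\mathbb R$ *valid for block $l$* if $F(z)\le0$ whenever $z\in Z$ and $s_l(z)\ge0$.

In each round $t=1,\dots,T$, block $l$ supplies a valid function $F_{l,t}$, which may depend on the past. It then computes a point $z_{l,t}=(u_{l,t},v_{l,t})\in Z$. Set $z_{l,t}=0$ for $t\le0$. Products, powers and inequalities of vectors are coordinatewise. Define

$$a_t=\operatorname{avg}_lv_{l,t},\qquad h_t=\tfrac12\operatorname{avg}_lv_{l,t}^2,\qquad L_t=h_t+\sum_{\tau\le t}a_\tau,\qquad \hat L_t=L_{t-2}+2a_{t-2}.$$

Let $\beta=1/100$, and let $q_t\in\Delta_n$ be proportional to $\exp(-\beta\hat L_t)$. Both $q_t$ and $q_{t+1}$ are known before round $t$. The step is

$$z_{l,t}\in\arg\min_{z\in Z}\Big\{F_{l,t}(z)+\langle p_l,u\rangle-\langle q_t(1+v_{l,t-1}),v\rangle+\tfrac12\langle q_{t+1},v^2\rangle\Big\}.\tag{2}$$

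The output is $\bar q=\frac1T\sum_{t=1}^Tq_t$. Define the cumulative violation of block $l$ as

$$\operatorname{viol}_l=\max_e\Big(-\sum_{t=1}^Ts_l(z_{l,t})_e\Big).$$

**Proposition 4.** For any valid penalties,

$$T\big(f(\bar q)-f^*\big)+\operatorname{avg}_l\Big(\sum_{t=1}^TF_{l,t}(z_{l,t})-\operatorname{viol}_l\Big)\le100\ln n+2.$$

*Proof.* Put $b_{l,t}=q_t+q_tv_{l,t-1}-q_{t+1}v_{l,t}$. Optimality in (2) gives, for every $z\in Z$,

$$F_{l,t}(z_{l,t})+\langle p_l,u_{l,t}\rangle\le F_{l,t}(z)+\langle p_l,u\rangle+\langle b_{l,t},v_{l,t}-v\rangle.$$

Choose $z$ optimal in (1) for $\bar q$, so that $F_{l,t}(z)\le0$. Since $\sum_tb_{l,t}=T\bar q-q_{T+1}v_{l,T}$, summing over $t$ gives

$$TW_l(\bar q)+\sum_t\big(F_{l,t}(z_{l,t})+\langle p_l,u_{l,t}\rangle\big)\le1+\sum_t\langle b_{l,t},v_{l,t}\rangle.\tag{3}$$

Let $g_t=\operatorname{avg}_l(v_{l,t}-v_{l,t-1})^2$. Then

$$\operatorname{avg}_l\langle b_{l,t},v_{l,t}\rangle=\langle q_t,\ a_t+h_t+h_{t-1}-\tfrac12g_t\rangle-2\langle q_{t+1},h_t\rangle.$$

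Sum over $t$, shift the index in the last term, and drop $-2\langle q_{T+1},h_T\rangle\le0$. This gives

$$\operatorname{avg}_l\sum_t\langle b_{l,t},v_{l,t}\rangle\le\sum_t\langle q_t,L_t-L_{t-1}\rangle-\tfrac12\sum_t\langle q_t,g_t\rangle.\tag{4}$$

To bound the first sum, consider the prediction error

$$r_t=L_t-\hat L_t=(a_t-a_{t-1})+2(a_{t-1}-a_{t-2})+(h_t-h_{t-2}).$$

We have $|r_t|\le5/2$. Both $|a_t-a_{t-1}|$ and $|h_t-h_{t-1}|$ are at most $\sqrt{g_t}$, so

$$r_t^2\le(2\sqrt{g_t}+3\sqrt{g_{t-1}})^2\le13(g_t+g_{t-1}).$$

The entries of $\hat L_t-\hat L_{t-1}$ lie in $[-5/2,7/2]$, so $q_t\le\exp(6\beta)q_{t-1}\le2q_{t-1}$. As $g_0=0$, it follows that

$$\beta\sum_t\langle q_t,r_t^2\rangle\le0.39\sum_t\langle q_t,g_t\rangle.\tag{5}$$

Let $P(L)=\beta^{-1}\ln\sum_j\exp(-\beta L_j)$. This function is convex and $\nabla P(\hat L_t)=-q_t$. Using $\exp(-x)\le1-x+x^2$ for $|x|\le1$, and then convexity, we get

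$$P(L_t)-P(\hat L_t)\le-\langle q_t,r_t\rangle+\beta\langle q_t,r_t^2\rangle,\qquad P(\hat L_t)-P(L_{t-1})\le-\langle q_t,\hat L_t-L_{t-1}\rangle.$$

Add these, sum over $t$, and combine with (4) and (5). For an optimal barycenter $q^*$ we obtain

$$\operatorname{avg}_l\sum_t\langle b_{l,t},v_{l,t}\rangle\le P(0)-P(L_T)\le100\ln n+\tfrac12+\sum_t\langle q^*,a_t\rangle.\tag{6}$$

Finally, let $\pi_l^*\in\Pi(p_l,q^*)$ be an optimal plan. It has total mass 1, so

$$\sum_t\big(\langle q^*,v_{l,t}\rangle-\langle p_l,u_{l,t}\rangle\big)=\sum_t\langle\pi_l^*,C_l-s_l(z_{l,t})\rangle\le TW_l(q^*)+\operatorname{viol}_l.$$

Average (3) over $l$, and apply (6) and this last inequality. ∎

## 4. Penalties that pay for violation and movement

Fix a block and drop the index $l$. In this section $z_0=0$, and $z_1,\dots,z_T$ are arbitrary points of $Z$. Define

$$y_t=\frac1{t+1}\sum_{\tau=0}^tz_\tau,\qquad S_t=(t+1)s(y_t)=C+\sum_{\tau=1}^ts(z_\tau),\qquad d_t=z_t-y_{t-1}.$$

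The entries of $S_t$ are at most $3T$, and each changes by at most 2 per round. For every $z$,

$$s(z)=S_{t-1}/t-D(z-y_{t-1}).\tag{7}$$

Let $\alpha\ge1$ be a polylogarithmic parameter, to be fixed in Section 5. Put

$$\lambda=\ln N>1,\qquad\Lambda=1+\ln T,\qquad\rho=\frac1{4\lambda\Lambda},\qquad K=\frac{24\alpha}\rho,\qquad\delta=\frac{12}K=\frac\rho{2\alpha}.$$

### The weight function

Define the continuous nonincreasing function

$$\psi(\sigma)=\begin{cases}1,&\sigma\le-K\lambda,\\ N^{-1}\exp(-\sigma/K),&-K\lambda\le\sigma\le0,\\ N^{-1}(1+\sigma/K)^{-1},&\sigma\ge0.\end{cases}$$

Write $\chi=\ln\psi$. Differentiating on each of the three intervals gives

$$|\chi'(\sigma)|\le\frac{\min\{1,N\psi(\sigma)\}}K,\qquad|\sigma\chi'(\sigma)|\le\lambda.\tag{8}$$

The slowly decaying tail of $\psi$ gives the factor $N\psi$ in (8). This will let us charge weight updates to weighted movement.

For $\sigma\le3T$, define the positive convex potential

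$$\varphi(\sigma)=K/N+\int_\sigma^{3T}\psi.$$

It satisfies

$$\psi(\sigma)|\sigma|\le\lambda\varphi(\sigma),\qquad\varphi(\sigma)\ge-\sigma-K\lambda,\qquad N\varphi(0)\le2K\Lambda.\tag{9}$$

The first two inequalities follow by considering three cases:

- If $\sigma\ge0$, then $\psi(\sigma)\sigma\le K/N\le\varphi(\sigma)$.
- If $-K\lambda\le\sigma\le0$, then $\varphi(\sigma)\ge K/N+\int_\sigma^0\psi=K\psi(\sigma)$.
- If $\sigma=-K\lambda-r$ with $r\ge0$, then $\varphi(\sigma)\ge K+r$.

The third follows from $N\varphi(0)=K+K\ln(1+3T/K)$.

### The penalty

For positive edge weights $x$, let $\|d\|_x=\sum_ex_e|(Dd)_e|$. For a graph $G$ with capacities $c_{ab}$ whose vertex set contains $V_l$, let

$$\operatorname{TV}_G(\xi)=\sum_{ab\in E(G)}c_{ab}|\xi_a-\xi_b|,\qquad\|d\|_G=\min\{\operatorname{TV}_G(\xi):\xi|_{V_l}=d\}.$$

Both $\|\cdot\|_x$ and $\|\cdot\|_G$ are seminorms on $\mathbb R^{V_l}$.

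Suppose that at the start of each round $t$ we have weights $x_t$ and a tree $\mathcal T_t$ such that:

- **(I1)** $|\ln x_{t,e}-\chi(S_{t-1,e})|\le4/K$ for every edge $e$.
- **(I2)** $\alpha^{-1}\|d\|_{x_t}\le\|d\|_{\mathcal T_t}\le\|d\|_{x_t}$ for every $d$.

Define

$$\Gamma_t=\frac1t\sum_ex_{t,e}|S_{t-1,e}|,\qquad\omega_t=\prod_{\tau=t+1}^T\Big(1+\frac1{\Lambda\tau}\Big)\in[1,3],$$

and let

$$F_t(z)=\omega_t\Big(-\langle x_t,s(z)\rangle+\rho\|z-y_{t-1}\|_{\mathcal T_t}-\rho\Gamma_t\Big).\tag{10}$$

Additive constants do not affect (2), so the algorithm never computes $\Gamma_t$. The *movement* in round $t$ is $M_t=\|d_t\|_{x_t}$.

**Proposition 5.** Under (I1) and (I2), every $F_t$ is valid, and

$$\sum_{t=1}^TF_t(z_t)\ge\operatorname{viol}+\delta\sum_{t=1}^TM_t-B,\qquad\text{where }B=1+K\lambda+6K\Lambda.$$

*Proof.* The function $F_t$ is convex. If $s(z)\ge0$, then (I2) and (7) give $\|z-y_{t-1}\|_{\mathcal T_t}\le\langle x_t,s(z)\rangle+\Gamma_t$. Since $\rho\le1$, it follows that $F_t(z)\le0$. So $F_t$ is valid.

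Let $\Phi_t=\sum_e\varphi(S_{t,e})$. By (I1) and (8), $|\chi(S_{t,e})-\ln x_{t,e}|\le6/K$, and hence $|\psi(S_{t,e})-x_{t,e}|\le\delta x_{t,e}$. Convexity of $\varphi$ and (7) give

$$\Phi_t-\Phi_{t-1}\le-\sum_e\psi(S_{t,e})s(z_t)_e\le-\langle x_t,s(z_t)\rangle+\delta(M_t+\Gamma_t).$$

By (I2), $\rho\|d_t\|_{\mathcal T_t}\ge2\delta M_t$. By (I1) and (9), $\Gamma_t\le2\lambda\Phi_{t-1}/t$. Since $\delta\le\rho$, we obtain

$$\frac{F_t(z_t)}{\omega_t}\ge\Phi_t-\Phi_{t-1}+\delta M_t-2\rho\Gamma_t\ge\Phi_t-\Big(1+\frac1{\Lambda t}\Big)\Phi_{t-1}+\delta M_t.$$

Thus $F_t(z_t)\ge\omega_t\Phi_t-\omega_{t-1}\Phi_{t-1}+\delta M_t$. Summing gives

$$\sum_tF_t(z_t)\ge\Phi_T-3\Phi_0+\delta\sum_tM_t.$$

By (9) and $0\le C\le1$, we have $\Phi_T\ge\operatorname{viol}-1-K\lambda$ and $\Phi_0\le2K\Lambda$. ∎

## 5. Maintaining the penalties

Let $\mathcal M=\sum_{l,t}M_{l,t}$ be the total movement over all blocks and rounds.

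**Proposition 6.** There is a polylogarithmic $\alpha$ such that, for any adaptively chosen points $z_{l,t}\in Z$, one can w.h.p. maintain (I1) and (I2) in all blocks using

$$\tilde O(mN+N\mathcal M+mnT)$$

operations in total. Each tree has $\tilde O(n)$ nodes and polylogarithmic height. The row and column sums of each weight matrix are maintained as well.

*Proof.* Initialize $x_e=\psi(C_e)$ in every block. Every stored weight will be a past value of $\psi(S_e)$, so it lies in $[1/(2NT),1]$. Say that $e$ has *class* $k$ if $2^{-k-1}<x_e\le2^{-k}$. There are $O(\log(NT))$ classes.

For each class, apply Fact A to the graph on $\bigsqcup_lV_l$ formed by the edges of that class. Each piece is connected, so it lies within one block. For a piece $H$ of class $k$, put $c_H=2^{-k}$. Using the reported changes, we keep the degree and adjacency list of every pair $(H,i)$ with $i\in V(H)$. There are $\tilde O(n)$ such pairs per block at any time.

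**Step 1: a vertex formula for the movement.** Given $d\in\mathbb R^{V_l}$, let $\mu_H(d)$ be a median of $d$ on $V(H)$, weighted by $\deg_H$. Summing over the pieces of the block, define

$$\|d\|_*=\sum_Hc_H\sum_{i\in V(H)}\deg_H(i)\,|d_i-\mu_H(d)|.$$

Then

$$\|d\|_x\le\|d\|_*\le(2/\kappa)\|d\|_x.\tag{11}$$

The left inequality follows from the triangle inequality and $x_e\le c_H$. For the right one, consider the sets $\{i:d_i>\theta\}$ for $\theta>\mu_H(d)$ and $\{i:d_i<\theta\}$ for $\theta<\mu_H(d)$. Each has at most half the volume of $H$. Applying expansion and integrating over $\theta$ gives

$$\kappa\sum_i\deg_H(i)|d_i-\mu_H(d)|\le\sum_{e\in E(H)}|(Dd)_e|.$$

Now use $c_H\le2x_e$.

**Step 2: the trees.** At the start of each round, build a graph $G$ as follows. Start with $\bigsqcup_lV_l$. For each piece $H$, add a new vertex and join it to each $i\in V(H)$ with capacity $c_H\deg_H(i)$. This makes each block connected. Then join one vertex of each block to a common new vertex with capacity 1.

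The graph $G$ is connected and has $\tilde O(mn)$ edges. After scaling, its capacities are polynomially bounded integers. For $d\in\mathbb R^{V_l}$ we have $\|d\|_G=\|d\|_*$. Indeed, a weighted median is an optimal value at each star center, and the extension can be constant outside the block.

Apply Fact B with fresh randomness to obtain a tree $\mathcal T$. For any $\xi\in\mathbb R^{V(G)}$, the least total variation of an extension of $\xi$ to $\mathcal T$ lies between $\operatorname{TV}_G(\xi)$ and $\alpha_0\operatorname{TV}_G(\xi)$. For the lower bound, integrate the left inequality of Fact B over the level sets of an extension. For the upper bound, write $\xi$ as a constant plus a nonnegative combination of the indicators of its upper level sets, extend each indicator by a minimum cut, and add the extensions. Consequently

$$\|d\|_*\le\|d\|_{\mathcal T}\le\alpha_0\|d\|_*\qquad(d\in\mathbb R^{V_l}).$$

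For block $l$, keep only the paths from $V_l$ to the root. This does not change the seminorm and leaves $\tilde O(n)$ nodes. Multiply the capacities by $\kappa/(2\alpha_0)$. By (11), the resulting tree satisfies (I2) with $\alpha=2\alpha_0/\kappa$. This step costs $\tilde O(mn)$ per round.

**Step 3: the update rule.** We maintain $y_t$ explicitly, so any single entry $S_{t,e}$ can be computed in $O(1)$ operations.

To *inspect* an edge $e$ at the end of round $t$, test whether $|\ln x_e-\chi(S_{t,e})|>1/K$. If so, *reset* it: set $x_e=\psi(S_{t,e})$, update its row and column sums, and move it to its new class if the class has changed.

Keep a counter for every pair $(H,i)$, equal to zero when the pair is created. Keep also one clock, initially zero. At the end of round $t$, do the following.

1. Add $c_H|d_{t,i}-\mu_H(d_t)|$ to the counter of each pair $(H,i)$. If a counter exceeds $1/(2N)$, zero it and queue all edges of $H$ incident to $i$.
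2. Add $\lambda/t$ to the clock. If it exceeds $1/K$, zero it and queue all edges.
3. Inspect queued edges until the queue is empty. Whenever an edge enters a piece during this process, queue it.

An edge is reset at most once per round, so the process terminates. For the same reason, Fact A receives only polynomially many updates.

**Step 4: proof of (I1).** We first show that if (I1) holds in round $t$, then

$$|\chi(S_{t,e})-\chi(S_{t-1,e})|\le\frac\lambda t+\frac{2N}Kx_{t,e}|(Dd_t)_e|.\tag{12}$$

Put $S'=(1+1/t)S_{t-1,e}$. By the second bound in (8), moving from $S_{t-1,e}$ to $S'$ changes $\chi$ by at most $\lambda\ln(1+1/t)\le\lambda/t$.

By (7), $S_{t,e}=S'-(Dd_t)_e$. Both $S'$ and $S_{t,e}$ are within 2 of $S_{t-1,e}$. Between them we therefore have $\psi\le\exp(6/K)x_{t,e}\le2x_{t,e}$, and so $|\chi'|\le2Nx_{t,e}/K$ by (8). This proves (12).

Now (I1) holds in round 1. Assume it holds through round $t$, and fix an edge $e$. Let $\tau\le t$ be the last round in which $e$ was inspected, with $\tau=0$ if there is none. Its current weight satisfies $|\ln x_e-\chi(S_{\tau,e})|\le1/K$.

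During rounds $\tau+1,\dots,t$, the edge kept its weight and its piece. Neither of its two endpoint counters was zeroed, and neither was the clock. Hence

$$\sum_{r=\tau+1}^tx_e|(Dd_r)_e|\le\frac1N,\qquad\sum_{r=\tau+1}^t\frac\lambda r\le\frac1K.$$

By (12), $|\chi(S_{t,e})-\chi(S_{\tau,e})|\le3/K$. This proves (I1) in round $t+1$.

**Step 5: the total work.** Before each reset of an edge, $\chi(S_e)$ has moved by more than $1/K$ since its weight was last set. Summing (12) over blocks, edges and rounds gives

$$\#\text{resets}\le mNK\lambda\Lambda+2N\mathcal M.\tag{13}$$

There are $mN$ initial insertions and at most two graph updates per reset. By Fact A, the time spent on the decompositions is $\tilde O(mN+N\mathcal M)$. The number $J$ of times an edge enters a piece obeys the same bound.

It remains to count inspections. Rule 3 queues at most $J$ edges, and rule 2 queues at most $mNK\lambda\Lambda$.

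For rule 1, fix an edge $e$, one uninterrupted stay of $e$ in a piece $H$, and one endpoint $i$ of $e$. During this stay, the counter of $(H,i)$ queues $e$ at most $1+2NA$ times, where $A$ is the total added to that counter during the stay. When we sum over edges, stays and endpoints, each increment is counted $\deg_H(i)$ times. By (11), rule 1 therefore queues at most

$$2J+2N\sum_{l,t}\|d_{l,t}\|_*\le2J+4N\mathcal M/\kappa$$

edges. Here each $\|d_{l,t}\|_*$ refers to the pieces at the start of round $t$.

The averages, medians and counters cost $\tilde O(mn)$ per round. A union bound over the uses of Facts A and B completes the proof. ∎

## 6. Computing a step

**Lemma 7.** Given the data maintained in Proposition 6, the step (2) with penalty (10) can be computed exactly in $\tilde O(n)$ operations per block.

*Proof.* We use the standard dynamic program for total variation on a tree; see [17].

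Up to a constant, $-\langle x,s(z)\rangle=\langle x^{\mathsf T}\mathbf1,v\rangle-\langle x\mathbf1,u\rangle$. This term needs only the row and column sums of $x$. Substitute $\xi=z-y_{t-1}$ on $V_l$, and treat the values at the other tree nodes as variables. Then (2) takes the form

$$\min_{\xi_a\in I_a}\ \sum_a\theta_a(\xi_a)+\sum_{ab\in E(\mathcal T_t)}c'_{ab}|\xi_a-\xi_b|.$$

Here $c'_{ab}\ge0$, each $\theta_a$ is a convex polynomial of degree at most two, and each $I_a\subseteq[-1,1]$ is a closed interval. At nodes outside $V_l$ we take $\theta_a=0$ and $I_a=[-1,1]$. This loses nothing, because clipping does not increase total variation.

From the leaves upward, compute on $I_a$ the function

$$\Theta_a(\xi)=\theta_a(\xi)+\sum_{b\text{ child of }a}\ \min_{\xi'\in I_b}\big\{\Theta_b(\xi')+c'_{ab}|\xi-\xi'|\big\}.$$

Regard $\Theta_b'$ as $-\infty$ to the left of $I_b$ and $+\infty$ to its right. The derivative of the inner minimum is then $\Theta_b'$ clipped to $[-c'_{ab},c'_{ab}]$. Thus all derivatives are nondecreasing and piecewise affine, and each node adds at most four breakpoints.

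A node whose subtree has $k$ nodes is processed in $O(k\log(2k))$ operations by sorting the breakpoints. Since the height is polylogarithmic, the total is $\tilde O(n)$. Minimizing at the root and backtracking gives an optimizer within the same bound. ∎

## 7. Proof of Theorem 1

Normalize as in Section 2. Run (2) with the penalties (10), maintained by Proposition 6. On the high-probability event that the graph routines succeed, Propositions 4 and 5 give

$$\boxed{\;T\big(f(\bar q)-f^*\big)+\frac\delta m\,\mathcal M\le R\;}\qquad\text{where }R=100\ln n+2+B.\tag{14}$$

The quantities $R$ and $1/\delta$ are polylogarithmic in $mnT$. Choose $T$ to be the least power of two with $T\ge R/\varepsilon$, so that $T=\tilde O(1/\varepsilon)$.

Both terms on the left of (14) are nonnegative. Hence

$$f(\bar q)-f^*\le\varepsilon,\qquad\mathcal M\le mR/\delta=\tilde O(m).$$

By Proposition 6 and Lemma 7, the number of operations is

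$$\tilde O(mN+N\mathcal M+mnT)=\tilde O(mn^2+mn/\varepsilon).$$

We abort any run that exceeds this bound. Undoing the normalization, we obtain an $(\varepsilon/2)$-barycenter $q$ of the original instance in $\tilde O(mn^2+mn\bar c/\varepsilon)$ operations.

Finally, for each $l$ with $C_l\ne0$, apply Fact C to $(p_l,q,C_l/\|C_l\|_\infty)$ with accuracy $\varepsilon/(2\bar c)$. Repeat each call $O(\log(mn))$ times and keep the cheapest feasible plan. If $C_l=0$, use $p_lq^{\mathsf T}$. This takes $\tilde O(mn^2)$ operations and w.h.p. adds at most $\varepsilon/2$ to the weighted cost. ∎

## 8. Lower bounds

### Proof of Theorem 2

Let $k=\lfloor n/2\rfloor$, and let each $p_l$ be uniform on the first $k$ rows. Label $2k$ of the columns by pairs $(j,\pm1)$ with $j\in[k]$. Choose independent uniform permutations $\sigma_l$ of $[k]$ and, independently of them, signs $b_{lj}\in\{\pm1\}$ as specified below. Row $i\le k$ of $C_l$ has a zero in column $(j,b_{lj})$, where $j=\sigma_l(i)$. All other entries equal 1.

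We allow the algorithm a stronger query $(l,i,j)$. It reports whether $\sigma_l(i)=j$. If so, the query is a *hit* and also reveals $b_{lj}$. We may assume that no query is repeated.

**Claim.** With at most $Q$ queries, the expected number of hits is at most $8Q/k$.

Fix the signs and the algorithm's random bits. The run is then determined by the set of steps at which hits occur. A given set of $h$ steps prescribes $h$ values of the permutations, say $h_l$ values of $\sigma_l$. Its probability is at most

$$\prod_l\frac{(k-h_l)!}{k!}\le(e/k)^h,$$

because $k!/(k-h_l)!\ge(k!)^{h_l/k}\ge(k/e)^{h_l}$. Hence $\mathbb E\,2^{\text{hits}}\le(1+2e/k)^Q$. Jensen's inequality gives $\mathbb E[\text{hits}]\le2eQ/(k\ln2)\le8Q/k$, which proves the claim.

**(a)** Put $m_0=\min\{m,\lfloor1/(400\varepsilon^2)\rfloor\}\ge1$. Give weight $1/m_0$ to the first $m_0$ blocks and discard the others by giving them weight zero. Choose the signs independently and uniformly, and let $\bar b_j=m_0^{-1}\sum_{l\le m_0}b_{lj}$.

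For the output $q$, put $r_{j,\pm}=\min\{kq_{(j,\pm1)},1\}$ and $\xi_j=r_{j,+}-r_{j,-}\in[-1,1]$. The zeros of $C_l$ lie in distinct rows and columns, so

$$W_l(q)=1-\frac1k\sum_jr_{j,b_{lj}}.$$

Define $X=\frac1k\sum_j\bar b_j\xi_j$ and $Y=\frac1k\sum_j|\bar b_j|$. Since $\sum_j(r_{j,+}+r_{j,-})\le k$, we have $f(q)\ge(1-X)/2$. Putting mass $1/k$ on a majority sign for each $j$ shows that $f^*\le(1-Y)/2$.

Thus $X\ge Y-2\varepsilon$ when the algorithm succeeds, and $X\ge-Y$ always. By Hölder's inequality,

$$\mathbb E|\bar b_j|\ge(\mathbb E\bar b_j^2)^{3/2}(\mathbb E\bar b_j^4)^{-1/2}\ge(3m_0)^{-1/2}.$$

The success probability is at least $2/3$ on every instance, and $\varepsilon\le1/(20\sqrt{m_0})$. Therefore

$$\mathbb EX\ge\tfrac13\mathbb EY-2\varepsilon\ge0.09/\sqrt{m_0}.$$

For an upper bound, let $U_j$ be the sum of the revealed signs with index $j$. Given the run, the unrevealed signs remain independent and uniform. Each hit reveals a fresh uniform sign, so $\mathbb E\sum_jU_j^2=\mathbb E[\text{hits}]$. By Cauchy–Schwarz and the claim,

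$$\mathbb EX\le\frac1{km_0}\sum_j\mathbb E|U_j|\le\frac1{m_0}\sqrt{\frac{\mathbb E[\text{hits}]}k}\le\frac{\sqrt{8Q}}{m_0k}.$$

Comparing the two bounds gives $Q\ge m_0k^2/1000$.

**(b)** Use uniform weights on all $m$ blocks and set every sign to $+1$. Then $f^*=0$. On success, the plans put at least half of their total mass on zero entries.

After the algorithm stops with feasible plans, take each $l$ and each $i\le k$, draw a column from row $i$ of $k\pi_l$, and query that entry unless it is already known. This adds at most $mk$ queries, and the expected total number of hits is at least $\frac23\cdot\frac{mk}2$. The claim gives $8(Q+mk)/k\ge mk/3$. As $k\ge50$, this yields $Q\ge mk^2/48$. ∎

### Proof of Corollary 3

Given Theorems 1 and 2, it remains to find an ε-barycenter in $\tilde O(n^2/\varepsilon^2)$ operations when $\varepsilon\ge1/n$. We use standard stochastic mirror descent, with subgradients supplied by Sections 4–6. Put $\eta=\varepsilon/12$.

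Fix $l$ and $q$. Run the penalties (10) on this single block, choosing

$$z_t\in\arg\min_{z\in Z}\{F_t(z)+\langle p_l,u\rangle-\langle q,v\rangle\}.$$

The proof of Lemma 7 applies to this step. By validity and (1), each minimum is at most $-W_l(q)$.

Let $(\bar u,\bar v)$ be the average of $z_1,\dots,z_T$, and put $u'=\bar u+(\operatorname{viol}/T)\mathbf1$. Then $s_l(u',\bar v)\ge0$, and Proposition 5 gives

$$\langle q,\bar v\rangle-\langle p_l,u'\rangle\ge W_l(q)+\frac{\delta\sum_tM_t-B}T.$$

Weak duality at $q$ shows that $\sum_tM_t\le B/\delta$. Take $T=\tilde O(1/\eta)$ with $B/T\le\eta$. The run then costs $\tilde O(n^2+n/\eta)=\tilde O(n^2)$. Weak duality at any $q'\in\Delta_n$ gives

$$W_l(q')\ge W_l(q)+\langle\bar v,q'-q\rangle-\eta,\qquad\bar v\in[0,1]^n.$$

We may take the failure probability of this oracle to be at most $\eta$, returning $\bar v=0$ from an aborted run.

Now start from the uniform vector $q^{(1)}$ and perform $k_0=\lceil\eta^{-2}\ln n\rceil$ steps. In step $k$, draw $l$ from $w$, compute $\bar v^{(k)}$ at $q^{(k)}$, and set $q^{(k+1)}\propto q^{(k)}\exp(-\eta\bar v^{(k)})$. The exponential-weights regret bound gives

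$$\sum_k\langle\bar v^{(k)},q^{(k)}-q^*\rangle\le\frac{\ln n}\eta+\eta k_0\le2\eta k_0.$$

Adding the oracle error and its failure probability, the average of the $q^{(k)}$ has expected suboptimality at most $4\eta=\varepsilon/3$. By Markov's inequality, it is an ε-barycenter with probability at least $2/3$. ∎
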